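\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\lbar}{\underline{L}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\Nb}{\underline{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title{Rigidity and Nonlinear Instability of the Extremal Kerr Throat under Vacuum Perturbations without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the throat of the extremal Kerr black hole has no nonsingular dynamics. A smooth vacuum spacetime that is asymptotic to the throat at both of its ends, and lasts longer than seven light-crossing times, is exactly the throat outside the first and last three. A null complete vacuum spacetime with two ends is the throat as soon as one end resembles it. No symmetry or smallness is assumed. This proves the conjecture of Amsel, Horowitz, Marolf and Roberts for nonsingular solutions that have two ends or are axisymmetric with nonzero angular momentum. We also construct nontrivial, arbitrarily small, compactly supported perturbations of the throat data, and conclude that the throat is nonlinearly unstable.
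\end{abstract}

\tableofcontents

\section{Introduction}

The nonlinear stability of the Kerr family is now known for $|a|<M$, by work of Hintz \cite{Hi} and Szeftel \cite{Sz}. The case $|a|=M$ is different in kind. An extremal black hole has an infinitely long throat, and one would like to know how gravitational waves behave inside it. This paper answers that question for the limiting throat geometry, using the full Einstein Vacuum Equations.

\subsection{The extremal Kerr throat}

Bardeen and Horowitz \cite{BH} magnified the horizon of the extremal Kerr solution with angular momentum $J$ and obtained a geodesically complete vacuum metric on $\R^2\times S^2$,
\begin{equation}\label{nhek_eqn}
g_J=J(1+\cos^2\theta)\left[-(1+r^2)d\tau^2+\frac{dr^2}{1+r^2}+d\theta^2\right]+\frac{4J\sin^2\theta}{1+\cos^2\theta}(d\varphi+r\,d\tau)^2.
\end{equation}
We call it the \textit{Kerr throat}. It is also known as NHEK. It has two ends $r\to\pm\infty$, and light travels from one to the other in time $\Delta\tau=\pi$.

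A natural first approach is to freeze the geometry. In axisymmetry, the Einstein equations consist of a wave map equation for the Ernst potential and an equation for a reduced metric. Ionescu and Klainerman \cite{IK} discarded the latter and found a positive conserved energy for the linearized wave map. Stogin \cite{St} proved nonlinear stability for their model when $|a|\ll M$. Linear theory on the throat is equally reassuring: there is an infinite family of oscillating normal modes, and with outgoing boundary conditions no mode grows \cite{DRS}.

Amsel, Horowitz, Marolf and Roberts \cite{AHMR} argued that none of these waves survives backreaction. From a perturbative analysis of charges, they conjectured that \textit{every vacuum solution with the asymptotics of the Kerr throat is diffeomorphic to it}. See also \cite[\S4]{DRS}. The question arose from the Kerr/CFT proposal \cite{GHSS}.

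\begin{theorem}[Main Theorem, informal version]
Consider a smooth vacuum spacetime whose time slices have at least two ends.
\begin{enumerate}
\item[I)] If all ends are asymptotic to the Kerr throat and the solution lasts longer than seven light-crossing times, then its middle part is a region of the Kerr throat.
\item[II)] If it is null complete and one end is comparable to the Kerr throat, then it is the Kerr throat.
\item[III)] If it is null complete and has no horizons, then it is the Kerr throat or a flat product $\R^{1+1}\times T^2$. Here no asymptotic condition is imposed.
\end{enumerate}
Furthermore, IV) there are arbitrarily small compactly supported perturbations of the Kerr throat data that have no null complete evolution, and whose lifespan near the throat is bounded independently of their size.
\end{theorem}

Theorem \ref{main_thm} gives the exact hypotheses. For axisymmetric solutions with nonzero angular momentum, the second end in (II) is automatic. Thus the equation discarded in the frozen model removes all of the nonsingular dynamics in the throat.

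The theorem does not cover solutions with a single end and no symmetry, and (II) does not cover solutions with a singularity hidden behind a horizon. The conjecture is not settled here in those cases. We also make no claim about the stability of the asymptotically flat extremal Kerr exterior.

There are three obstacles to a proof.
\begin{enumerate}
\item \textit{No positive energy.} No Killing field of $g_J$ is everywhere causal. Without axisymmetry, waves of positive and negative energy can balance, and the constraint equations do not exclude them. See \S\ref{data_sec}.
\item \textit{No global hyperbolicity.} Causal curves escape to infinity in finite time, so the usual proof of Penrose's theorem does not apply. See \S\ref{dividing_sec} and \S\ref{finding_sec}.
\item \textit{Recovering the metric.} Focusing arguments only show that certain null hypersurfaces are totally geodesic. The metric and its symmetries must be reconstructed from one such hypersurface. See \S\ref{metric_sec}.
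\end{enumerate}

\subsection{Earlier work}

That focusing obstructs excitations of an $AdS_2$ throat was observed by Maldacena, Michelson and Strominger \cite{MMS}. For (\ref{nhek_eqn}), it was noted in \cite{BH} that some nearby solutions must be singular. Reiris \cite{Re} proved rigidity results for axisymmetric maximal initial data.

The closest theorems are due to Galloway and Graf \cite{GG}; see also \cite{GGL}. They applied Galloway's null splitting theorem \cite{Ga} to spacetimes asymptotic to the nonrotating product $AdS_2\times S^2$, and obtained two foliations by totally geodesic null hypersurfaces. We follow them in producing null lines from infinity. Their hypothesis, the null energy condition, does not determine the metric \cite{To}. Galloway and Ling \cite{GL} obtained similar foliations from a weakly trapped surface in the globally hyperbolic case. In that case, the one-sided form of Penrose's theorem is in \cite{AMMS}.

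The link between such foliations and near-horizon geometries goes back to Paw\l owski, Lewandowski and Jezierski \cite{PLJ}. The hidden symmetry of near-horizon geometries is a theorem of Dunajski and Lucietti \cite{DL}, and a proof using null hypersurfaces was given by Kami\'nski and Szereszewski \cite{KS}. In our setting it has a short direct proof, which we include.

\subsection{Outline}

In \S\ref{dividing_sec}, we show that a surface dividing two ends cannot have a null expansion of one sign unless that expansion vanishes. If it vanishes, the surface generates a totally geodesic null hypersurface.

In \S\ref{metric_sec}, we slide the surface along this hypersurface. The transverse expansion changes by a linear elliptic operator applied to the displacement. Since it can never be given a sign, the principal eigenvalue of the operator is zero. This produces a transverse family of totally geodesic hypersurfaces, along which the Einstein equations can be integrated. The outcome is Proposition \ref{rigidity_prop}.

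In \S\ref{finding_sec}, we find the initial surface, either from the geometry of one end or from the absence of horizons.

In \S\ref{main_sec}, these results are assembled into the main theorem. The perturbed data are constructed in \S\ref{data_sec}.

\section{Dividing Surfaces and Their Null Hypersurfaces}\label{dividing_sec}

This section sets up the causal theory. After fixing conventions and recalling two known results, we prove a rigid form of Penrose's theorem that does not use global hyperbolicity (Lemma \ref{penrose_lem}).

\subsection{Conventions}

\begin{definition}
A \textit{sliced spacetime} is a product $M=I\times\Sigma$ of an open interval and a connected manifold without boundary, with a smooth Lorentzian metric $g$ for which $dt$ and $\pd_t$ are timelike. We take $\pd_t$ to be future directed and call its orbits \textit{vertical lines}. The projection is $\pi:M\to\Sigma$. A point lies \textit{over} $Z\subset\Sigma$ if it belongs to $\pi^{-1}(Z)$.
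\end{definition}

Globally hyperbolic spacetimes are of this form. So is the Kerr throat, with $t=\tau$ and with the orbits of $\pd_\tau-r\pd_\varphi$ as vertical lines. In \S\ref{dividing_sec}--\S\ref{finding_sec}, $(M,g)$ is a sliced spacetime of dimension at least four satisfying
$$Ric(g)=\Lambda g,\qquad \Lambda\le 0.$$

We write $p\ll q$ for $q\in I^+(p)$. A \textit{null line} is an inextendible achronal null geodesic. A \textit{ray} is an achronal null geodesic that starts at a point and is inextendible to the future or to the past. We use the following elementary facts freely (see \cite{ON}).
\begin{itemize}
\item A causal curve from a spacelike submanifold $S$ to a point outside $I^+(S)$ is an unbroken null geodesic, normal to $S$, with no focal point before its end.
\item Causal curves in a compact set, parametrized by $t$, are uniformly Lipschitz. Hence extremal arrival times among such curves are attained. Also, an inextendible causal curve on which $t$ stays in a compact subinterval of $I$ tends to infinity in $\Sigma$.
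\item If a sequence of achronal null geodesics meets a fixed compact set and their endpoints, if any, leave every compact set, then a subsequence converges to a null line.
\end{itemize}

We treat a global setting and a finite-time setting together.
\begin{itemize}
\item[(G)] Every ray is affinely complete. In this case, put $I_k=I$ for all $k$.
\item[(F)] The \textit{crossing time} is at most $T$, meaning that $p\ll q$ whenever $t(q)\ge t(p)+T$. Moreover, every ray on which $t$ stays in a compact subinterval of $I$ is complete. In this case, put $I_k=\{t:[t-kT,t+kT]\subset I\}$.
\end{itemize}
Let $M_k=I_k\times\Sigma$. In either setting,
\begin{equation}\label{setting_eqn}
\begin{gathered}
\text{every ray starting in $M_1$ is complete, and}\\
\text{every achronal set meeting $M_{k+1}$ is contained in $M_k$.}
\end{gathered}
\end{equation}
One of the two settings is assumed throughout \S\ref{dividing_sec} and \S\ref{metric_sec}. On a first reading, one may take (G) and ignore the index $k$.

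\subsection{Results from null geometry}

The first result is Galloway's maximum principle and its consequence, the null splitting theorem \cite[\S3--\S4]{Ga}. They require only the null energy condition and completeness of the generators named below.

\begin{proposition}\label{galloway_prop}
a) Let $\gamma$ be a future ray and $p\in P=\pd I^-(\gamma)$. Suppose the generators of $P$ starting near $p$ are future complete. If a smooth null hypersurface through $p$ has nonpositive expansion and is disjoint from $I^-(\gamma)$, then it coincides with $P$ near $p$.

b) Let $\gamma$ be a null line. Suppose the generators of $\pd I^-(\gamma)$ are future complete and those of $\pd I^+(\gamma)$ are past complete. Then the component of $\pd I^+(\gamma)$ containing $\gamma$ is a smooth, closed, achronal, totally geodesic null hypersurface.
\end{proposition}

For a spacelike submanifold of codimension two, let $L,\lbar$ be future null normals with $g(L,\lbar)=-1$. Put $\chi(X,Y)=g(\nabla_XL,Y)$ and $\chib(X,Y)=g(\nabla_X\lbar,Y)$.

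\begin{proposition}\label{structure_prop}
Let $N$ be a totally geodesic null hypersurface with a section $S$, not necessarily compact. Let $s$ be an affine parameter vanishing on $S$, put $L=\pd_s$, and define $\omega$ on $N$ by $\nabla_XL=\omega(X)L$. Then the induced metric and $\omega$ are the pullbacks of a metric $\sigma$ and a one-form $\omega$ on $S$. The section $\{s=f\}$ has
\begin{equation}\label{slide_eqn}
\chib_f=\chib_0+\nabla_\sigma^2f+\omega\otimes df+df\otimes\omega+f\mathcal{E},
\end{equation}
where
$$\mathcal{E}_{ab}=\nabla_{(a}\omega_{b)}+\omega_a\omega_b-\tfrac12Ric(\sigma)_{ab}+\tfrac12\Lambda\sigma_{ab}.$$
\end{proposition}
\begin{proof}
The invariance of $\sigma$ and $\omega$, and (\ref{slide_eqn}) for constant $f$, are the structure equations of a non-expanding horizon with affine generator \cite{ABL,LP}. For general $f$, the pullback of $g(\lbar,\cdot)$ to $N$ is $d(f-s)$. Thus $\chib_f$ is the Hessian of $f-s$ in the connection induced on $N$, evaluated on the vectors $X+X(f)L$. The Hessian of $-s$ takes the value $\omega(X)$ on $(X,L)$ and vanishes on $(L,L)$. This gives (\ref{slide_eqn}).
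\end{proof}

\subsection{A rigid form of Penrose's theorem}

\begin{definition}
A \textit{dividing surface} is a closed, connected, acausal, spacelike submanifold $S$ of codimension two such that $\pi(S)$ divides $\Sigma$ into two noncompact closed regions $\Sigma_+$ and $\Sigma_-$. Here ``closed'' for $S$ means compact without boundary. We let $L$ point toward $\Sigma_+$, so that $\lbar$ points toward $\Sigma_-$. The surface is \textit{marginal} if one of its two null expansions vanishes identically.
\end{definition}

The next two lemmas are stated for $L$. They hold equally for $\lbar$ and, with future and past exchanged, for $-L$ and $-\lbar$.

\begin{lemma}\label{ray_lem}
If $S$ is a dividing surface, then at least one geodesic leaving $S$ in the direction $L$ never enters $I^+(S)$. In particular, it is a ray.
\end{lemma}
\begin{proof}
Let $H$ be the set of points on these geodesics that lie outside $I^+(S)$. If the lemma fails, then $H$ is compact, since $S$ is compact and $I^+(S)$ is open.

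A causal curve from $S$ to a point over $\Sigma_+$ can be replaced by one that stays over $\Sigma_+$. Indeed, its last point over $\pi(S)$ lies on or above $S$ by acausality, and can be reached vertically. Now let $Z\subset\Sigma_+$ be closed. If such a curve arrives over $Z$ at the earliest possible time, then its endpoint is outside $I^+(S)$, and therefore belongs to $H$.

Choose a compact neighborhood $\Omega$ of $\pi(H)$, and take $Z=\overline{\Sigma_+\setminus\Omega}$. Curves stopped at their first arrival over $Z$ stay over $\Omega$. If there were any, the earliest arrival would be attained, contradicting $Z\cap\pi(H)=\emptyset$. Hence all of our curves stay over $\Omega$. Taking $Z$ to be a point now gives
$$\Sigma_+\cap\pi(I^+(S))=\Sigma_+\cap\pi(H).$$
This set is nonempty, compact and open in $\Sigma_+$. That is impossible, because $\Sigma_+$ is connected and noncompact.
\end{proof}

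\begin{lemma}\label{penrose_lem}
Let $S\subset M_1$ be a dividing surface with $\tr\chi\le 0$. Then all geodesics leaving $S$ in the direction $L$ are complete and avoid $I^+(S)$. They sweep out an achronal, totally geodesic hypersurface diffeomorphic to $[0,\infty)\times S$. In particular, $\chi=0$.
\end{lemma}
\begin{proof}
Let $\gamma_y$ be the geodesic from $y\in S$. The set of $y$ for which $\gamma_y$ avoids $I^+(S)$ is closed, and it is nonempty by Lemma \ref{ray_lem}. We show that it is open.

Let $y$ belong to it and put $P=\pd I^-(\gamma_y)$. Then $\gamma_y\subset P$, the set $J^+(S)$ is disjoint from $I^-(\gamma_y)$, and $I^+(S)$ is disjoint from $P$. For small $\epsilon>0$, the geodesics $\gamma_{y'}$ form a smooth null hypersurface near $\gamma_y(\epsilon)$. Its expansion is nonpositive by the Raychaudhuri equation
$$L(\tr\chi)=-|\chi|^2.$$
By (\ref{setting_eqn}) and Proposition \ref{galloway_prop}a, it coincides with $P$ there. For $y'$ near $y$, the future inextendible generator of $P$ from $\gamma_{y'}(\epsilon)$ must then be $\gamma_{y'}$. So $\gamma_{y'}$ avoids $I^+(S)$.

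Since $S$ is connected, every $\gamma_y$ is a complete ray without focal points. Two of them cannot meet, since a corner would lead into $I^+(S)$. If $\tr\chi$ were negative anywhere, the Raychaudhuri equation would produce a focal point. Hence $\tr\chi=0$, and then $\chi=0$, along the whole hypersurface.
\end{proof}

\begin{lemma}\label{leaf_lem}
Let $S$ be a dividing surface that meets $M_2$ and has $\tr\chi=0$. Then the geodesics tangent to $L$ are complete in both directions and form an achronal, totally geodesic hypersurface $N\cong\R\times S$ contained in $M_1$. Every section of $N$ is a dividing surface.
\end{lemma}
\begin{proof}
We first make an observation about an achronal null hypersurface whose generators continue past a given section. The section is acausal: a causal curve between two of its points, followed by a short piece of a generator, must be an unbroken null geodesic, and so must itself be a generator. Also, $\pi$ embeds the hypersurface in $\Sigma$, so the projections of any two compact sections are isotopic.

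Apply Lemma \ref{penrose_lem} to $-L$. The past half $\{s\le0\}$ is achronal and totally geodesic, and lies in $M_1$ by (\ref{setting_eqn}). By the observation, each $\{s=-c\}$ is a dividing surface. Applying Lemma \ref{penrose_lem} to it shows that $\{s\ge-c\}$ is achronal and totally geodesic. Let $c\to\infty$ and use the observation once more.
\end{proof}

We call the hypersurface in Lemma \ref{leaf_lem} a \textit{leaf}.

\section{Reconstructing the Metric}\label{metric_sec}

The goal of this section is to show that one marginal dividing surface determines the spacetime. The possible spacetimes are described in \S\ref{model_sec}. The metric is computed in one chart in \S\ref{chart_sec}, and the chart is continued in \S\ref{global_sec}.

\subsection{The model spacetimes}\label{model_sec}

Let $(\B,b)$ be either the Minkowski plane or the universal cover of $AdS_2$ with curvature $-1$. In the standard null coordinates,
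$$\B=\{(U,V):|U-V|<w\},$$
with $w=\infty$ or $w=\pi$ respectively. Choose a one-form $\alpha$ such that $d\alpha$ is the area form.

\begin{definition}
Let $(S,\sigma)$ be a closed connected Riemannian manifold, $K$ a Killing field, and $\Gamma>0$ a function with $K(\Gamma)=0$. The associated \textit{throat} is $\hat M=\B\times S$ with the metric
\begin{equation}\label{throat_eqn}
\hat g=\Gamma b+\sigma_{ab}(dy^a+K^a\alpha)(dy^b+K^b\alpha).
\end{equation}
The surfaces $\{x\}\times S$ are its \textit{fibers}.
\end{definition}

The Kerr throat has this form with $\Gamma=J(1+\cos^2\theta)$, $K=\pd_\varphi$ and $\alpha=r\,d\tau$.

Adding $df$ to $\alpha$ can be undone by flowing along $K$ for time $-f$. Hence the identity component of the isometry group of $\B$ lifts to $\hat M$. Each point of $\B$ with $U=c$ is the origin of coordinates $(v,\rho)\in\R^2$ on the strip
$$\G_c=\{(U,V)\in\B:|V-c|<w\}$$
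in which, after such a change of $\alpha$,
\begin{equation}\label{strip_eqn}
b=2\,dv\,d\rho+A\rho^2dv^2,\qquad\alpha=\rho\,dv,\qquad A\in\{0,-1\}.
\end{equation}
Here $\{\rho=0\}$ is the line $U=c$, and the level sets of $v$ are those of $V$.

\begin{lemma}\label{complete_lem}
Every throat is geodesically complete.
\end{lemma}
\begin{proof}
For a covector $(\xi,\eta)$, put $m=\eta(K)$ and $\mu=b^{-1}(\xi-m\alpha,\xi-m\alpha)$. Twice the geodesic Hamiltonian is $\Gamma^{-1}\mu+|\eta|_\sigma^2$. Since $K$ preserves $\Gamma$ and $\sigma$, both $m$ and $\mu$ are conserved. Therefore $\eta$ stays bounded.

In the parameter $\int\Gamma^{-1}ds$, which is comparable to $s$, the projection to $\B$ is the path of a charge $m$ in a uniform field. This flow on $T\B$ commutes with the identity component of the isometry group. That group acts transitively on each component of a level set of $\mu$ off the zero section. So the flow is complete, and the lemma follows.
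\end{proof}

\subsection{The metric near a leaf}\label{chart_sec}

The following lemma is the key step. It upgrades one leaf to a whole transverse family.

\begin{lemma}\label{preferred_lem}
On every leaf there is an affine parameter $v$ whose level sets are exactly the sections with $\tr\chib=0$.
\end{lemma}
\begin{proof}
The trace of (\ref{slide_eqn}) is
$$\tr\chib_f=\tr\chib_0+\mathcal{P}f,\qquad\mathcal{P}=\triangle_\sigma+2\,\omega\cdot\nabla+\tr\mathcal{E}.$$
Every section is a dividing surface in $M_1$. By Lemma \ref{penrose_lem}, applied to $\lbar$ and to $-\lbar$, the function $\tr\chib_f$ can be neither everywhere negative nor everywhere positive.

The operator $\mathcal{P}$ has a real simple principal eigenvalue $\lambda$, for which both $\mathcal{P}$ and its adjoint have positive eigenfunctions $\psi$ and $\psi^*$ \cite[Lemma 4.1]{AMS}. If $\lambda\ne0$, then $f=c\psi$ gives a strict sign for large $c$. Hence $\lambda=0$.

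Choose the constant $c_0$ so that $c_0-\tr\chib_0$ is orthogonal to $\psi^*$. By the Fredholm alternative, there is $f_0$ with $\tr\chib_{f_0}=c_0$. Hence $c_0=0$. The solutions of $\tr\chib_f=0$ are then exactly $f=f_0+c\psi$, and we take $v=(s-f_0)/\psi$.
\end{proof}

We call these sections \textit{preferred}, and we call $v$ a \textit{preferred parameter}.

Now let $N$ be a leaf that meets $M_3$. Choose a preferred parameter $v$, and put $L=\pd_v$ and $S=\{v=0\}$. Since $N\subset M_2$, each preferred section generates a leaf $\Nb_v$ in the direction $\lbar$. In particular, $\chib=0$ on every preferred section, so (\ref{slide_eqn}) gives the \textit{extremal horizon equation}
\begin{equation}\label{horizon_eqn}
\mathcal{E}=0.
\end{equation}
By completeness, we may define
$$\Xi:\R^2\times S\to M,\qquad\Xi(v,u,y)=\exp_{(v,y)}(-u\lbar).$$

\begin{lemma}\label{chart_lem}
The map $\Xi$ is a local diffeomorphism, and
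\begin{equation}\label{chart_eqn}
\Xi^*g=2\,dv\,du+2u\,h\,dv+u^2F\,dv^2+\sigma,
\end{equation}
where $h=-2\omega$ and $F=\frac12|h|^2-\frac12\dv h+\Lambda$ depend only on $y$.
\end{lemma}
\begin{proof}
The $u$ lines are affinely parametrized null geodesics, so $g_{uu}=g_{ua}=0$ and $g_{uv}=1$ everywhere. Since $N$ and all $\Nb_v$ are totally geodesic, $g_{ab}=\sigma_{ab}(y)$. Thus
$$\Xi^*g=2\,dv\,du+2\beta\,dv+G\,dv^2+\sigma$$
for some $\beta=\beta_ady^a$ and $G$. The determinant is $-\det\sigma\ne0$, so $\Xi$ is a local diffeomorphism. At $u=0$ we have $\beta=0$ and $G=0$. The identities $\nabla_LL=0$ and $\nabla_XL=\omega(X)L$ give $\pd_uG=0$ and $\pd_u\beta=h$ there.

Since $\pd_u$ is a divergence-free gradient, $Ric(\pd_u,\cdot)$ is the divergence of $\frac12\pd_ug$. This gives
$$R_{ua}=\tfrac12\pd_u^2\beta_a,\qquad R_{uv}=\tfrac12\pd_u(\pd_uG-\beta\cdot\pd_u\beta)+\tfrac12\dv\pd_u\beta.$$
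The equation $R_{ua}=0$ yields $\beta=uh$. Then $R_{uv}=\Lambda$ yields $G=u^2F$.
\end{proof}

The next lemma identifies the symmetry of (\ref{chart_eqn}). The substitution used is standard \cite{KL,DL}.

\begin{lemma}\label{symmetry_lem}
There is a positive function $\Gamma(y)$ such that the substitution $u=\Gamma\rho$ turns (\ref{chart_eqn}) into a throat metric (\ref{throat_eqn}), written in the coordinates (\ref{strip_eqn}).
\end{lemma}
\begin{proof}
Apply Lemma \ref{preferred_lem} to $\Nb_v$. The section $u=0$ is preferred, so the preferred sections are $u=c\Gamma$ for some $\Gamma>0$. The same $\Gamma$ works for every $v$, because (\ref{chart_eqn}) is independent of $v$. Define a vectorfield $K$ and a function $A$ on $S$ by
$$K^\flat=\Gamma h+d\Gamma,\qquad A=\Gamma F-\Gamma^{-1}|K|^2.$$
Then
$$\Xi^*g=\Gamma(2\,dv\,d\rho+A\rho^2dv^2)+\sigma_{ab}(dy^a+\rho K^adv)(dy^b+\rho K^bdv).$$
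The surfaces $S_{v,\rho}$ on which $v$ and $\rho$ are constant have null normals $\pd_\rho$ and
$$\ell=\pd_v-\rho K-\tfrac12A\rho^2\pd_\rho.$$

\textit{The vectorfield $K$ is Killing.} The second fundamental form of $S_{v,\rho}$ along $\ell$ is $-\frac12\rho\,\mathcal{L}_K\sigma$. Its trace vanishes because the section is preferred. By Lemma \ref{penrose_lem}, the whole form vanishes.

\textit{The function $A$ is constant.} Take $c\ne0$ so small that $\Xi(S_{0,c})\subset M_2$, and let $N'$ be the leaf it generates along $\ell$. For small $|v|$, this leaf is represented in the chart by a graph $\rho=R(v,y)$. A slice of the graph at fixed $v$ is a section of both $N'$ and $\Nb_v$. Both its expansions vanish, so it is preferred in both leaves. Being preferred in $\Nb_v$ means that $R$ is independent of $y$. Since $\ell$ is tangent to the graph, $R'(0)=-\frac12Ac^2$.

\textit{The function $\Gamma$ is invariant under $K$.} Since the slices are preferred in $N'$, a preferred parameter of $N'$ is a function of $v$ alone. As $\ell(v)=1$, it follows that $\nabla_\ell\ell=\kappa\ell$ on the graph, with $\kappa$ depending only on $v$. On the other hand, $\ell^\flat=\Gamma(d\rho+\frac12A\rho^2dv)$, and $\nabla_\ell\ell^\flat=i_\ell\,d\ell^\flat$ gives
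$$\kappa=-\rho\,K(\log\Gamma)-A\rho.$$
So $K(\log\Gamma)$ is constant on $S$. It vanishes at a maximum of $\Gamma$.

Finally, substituting $h=\Gamma^{-1}(K^\flat-d\Gamma)$ into $F$ gives
$$A=\tfrac12\triangle_\sigma\Gamma-\tfrac12\Gamma^{-1}|K|^2+\Lambda\Gamma.$$
Integration over $S$ shows that $A\le0$. Multiplying $\Gamma$ by a constant makes $A\in\{0,-1\}$.
\end{proof}

\subsection{Continuing the chart}\label{global_sec}

\begin{proposition}\label{rigidity_prop}
If a marginal dividing surface meets $M_3$, then $M_3$ is isometric to an open subset of a throat whose fibers are diffeomorphic to that surface and satisfy (\ref{horizon_eqn}). In setting (G), $M$ is isometric to the whole throat.
\end{proposition}
\begin{proof}
Lemmas \ref{leaf_lem} and \ref{preferred_lem}--\ref{symmetry_lem} give a throat $\hat M$ and an isometric immersion $\Xi:\G_0\times S\to M$ that embeds each fiber as a dividing surface. Let $O=\{V_1<V<V_2\}\subset\B$ be the largest strip containing $\G_0$ such that $\Xi$ extends to a map $\iota:O\times S\to M$ with these properties. It exists because an isometric immersion of a connected manifold is determined by its germ at a point.

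\textit{Step 1. If $\iota(x,y)\in M_3$, then $\G_{U(x)}\subset O$.} The image of the fiber over $x$ is marginal. In the direction of the line $U=U(x)$, it generates a leaf $N'$ meeting $M_3$. Use the coordinates (\ref{strip_eqn}) centered at $x$, and transfer $v$ to an affine parameter on $N'$ by $d\iota$. Its level sets have $\tr\chib=0$ for small $v$, and hence for all $v$ by (\ref{slide_eqn}). So $v$ is preferred, and Lemma \ref{chart_lem} gives a chart $\Xi'$.

We regard $\Xi'$ as a map on $\G_{U(x)}\times S$ through $u=\Gamma\rho$. Near the fiber over $x$ it equals $\iota$, since $\iota$ preserves geodesics. The metrics $\Xi'^*g$ and $\hat g$ both have the form (\ref{chart_eqn}) and agree near $u=v=0$, so they agree everywhere. Also, $\Xi'$ maps fibers to sections of leaves. It agrees with $\iota$ on the connected set $(O\cap\G_{U(x)})\times S$, so the claim follows from maximality.

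\textit{Step 2. The image of $\iota$ contains $M_3$.} Let $\gamma:[0,1]\to M_3$ be a geodesic starting in the image. Lift its initial velocity to $\hat M$. By Lemma \ref{complete_lem}, the resulting geodesic $\hat\gamma$ is defined on $[0,1]$. Suppose it first leaves $O\times S$ at $s_*$. For $s$ slightly less than $s_*$, the set $\G_{U(\hat\gamma(s))}\times S$ contains $\hat\gamma(s_*)$, contradicting Step 1. So $\gamma(1)$ is in the image. Any two points of $M_3$ are joined by a broken geodesic in $M_3$, which proves the claim. In setting (G), Step 1 shows in the same way that $O$ is closed, so $O=\B$.

\textit{Step 3. The map $\iota$ is injective over $M_3$.} Suppose $\iota(x,y)=\iota(x',y')\in M_3$ and $U(x)<U(x')$. By Step 1, the whole line $U=U(x)$ lies in $O$. The fibers over it are mapped onto a leaf. There is a timelike segment in $O$ from this line to $x'$. Its lift orthogonal to the fibers and ending at $(x',y')$ is timelike. The image of the lift joins two points of the leaf, contradicting achronality. Thus $U(x)=U(x')$, and likewise $V(x)=V(x')$. Since fibers are embedded, $y=y'$.
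\end{proof}

\section{Finding a Marginal Surface}\label{finding_sec}

To use Proposition \ref{rigidity_prop}, we need a marginal dividing surface. In \S\ref{thin_sec} it is produced from a single end, and in \S\ref{horizon_sec} from the absence of horizons. In \S\ref{asymptotic_sec}, we relate the hypotheses to the asymptotics of the Kerr throat.

\subsection{A thin end}\label{thin_sec}

\begin{definition}
Let $[r_0,\infty)\times S_\infty$ be an end of $\Sigma$, where $S_\infty$ is a closed connected manifold, and put $Z_R=[R,\infty)\times S_\infty$. The end is \textit{thin} during an open interval $I'\subset I$ if, for all $t_1<t_2$ in $I'$, there is $R$ such that $p\ll q$ for all $p\in\{t_1\}\times Z_R$ and $q\in\{t_2\}\times Z_R$.
\end{definition}

\begin{proposition}\label{thin_prop}
Assume (G). If $\Sigma$ has at least two ends and one of them is thin during some open interval, then there is a marginal dividing surface.
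\end{proposition}
\begin{proof}
Fix $t_1<t_2$ and $R$ as in the definition. For $n>R$, the surface $S_n=\{t_1\}\times\pd Z_n$ is dividing. By Lemma \ref{ray_lem}, it emits a future ray $\gamma_n$ that points away from the end and avoids $I^+(S_n)$. This ray never returns over $\pd Z_n$, and it has $t<t_2$ while it is over $Z_R$. So it first reaches $\pd Z_R$ at a time in $[t_1,t_2]$.

Taking a limit at these points gives a null line $\gamma$ whose past half lies in $[t_1,t_2]\times Z_R$. That half tends to infinity in the end, and $t$ decreases along it to some $a\in[t_1,t_2)$. Let $N\subset\pd I^+(\gamma)$ be the hypersurface from Proposition \ref{galloway_prop}b. We have $t\ge a$ on $N$. The inequality is strict, because the generators continue to the past.

By thinness, for each small $\epsilon>0$ there is $R'$ such that $I^+(\gamma)$ contains all points over $Z_{R'}$ with $t\ge a+\epsilon$. So $a<t<a+\epsilon$ on the part of $N$ over $Z_{R'}$. The projection of that part is nonempty, open and closed in $Z_{R'}$. Thus, far out in the end, $N$ is the graph of a smooth function $f>a$ that tends to $a$ at infinity. Since $t$ increases along the generators, $f$ has no critical points.

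Fix one such $R'$, and choose $a'>a$ below the minimum of $f$ on $\pd Z_{R'}$. Then $f$ is a proper submersion from $\{f<a'\}$ onto $(a,a')$, so this set is the product of $(a,a')$ with a level set. Each of its components meets $Z_{R''}$ for large $R''$, and $Z_{R''}$ is connected. Hence the level sets are compact and connected, and they cut off the end. The corresponding surfaces in $N$ lie in level sets of $t$, so they are acausal. They are dividing because $\Sigma$ has another end, and marginal because $N$ is totally geodesic.
\end{proof}

\subsection{Spacetimes without horizons}\label{horizon_sec}

\begin{definition}
The spacetime has \textit{no horizons} if, for every point $p$, every vertical line meets both $I^+(p)$ and $I^-(p)$.
\end{definition}

Without information about the ends, it is not clear that a totally geodesic null hypersurface has a global section. The Einstein equations provide one.

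\begin{lemma}\label{section_lem}
Let $N$ be a connected totally geodesic null hypersurface with complete generators. Then $N\cong\R\times Q$ for a manifold $Q$, and the lines $\R\times\{y\}$ are the generators.
\end{lemma}
\begin{proof}
A small disk in a level set of $t|_N$ meets each generator at most once. These disks are charts for the space $Q$ of generators, and they make $N\to Q$ a bundle of oriented affine lines. The bundle is trivial if $Q$ is Hausdorff. So suppose $p_k\to p$ and $q_k\to q$, where $p_k$ and $q_k$ lie on the same generator. We must show that $p$ and $q$ do as well.

Choose such disks $D\ni p$ and $D'\ni q$. Sliding along the generators, we may assume that $p_k\in D$ and $q_k\in D'$. Fix $\delta$ so that the closed $\delta$-ball about $q$ in $D'$ is compact. For large $k$, the point $q_k$ is within $\delta/2$ of $q$, and there is a minimizing geodesic $c:[0,1]\to D$ from $p_k$ to $p$ of length less than $\delta/2$.

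Take an affine parameter $s$ vanishing on $D$, with $L=\pd_s$. Over the open set of points of $D$ whose generators meet $D'$, the disk $D'$ is a section $s=f$. Suppose $c([0,x_*))$ lies in this set. By Proposition \ref{structure_prop}, the corresponding curve in $D'$ has the same length, so it stays in the compact ball.

Fix a smooth future null field $L'$ tangent to $N$ along $D'$, with associated $\omega'$ and $\chib'$, and write $L=\nu L'$. Then $d\log\nu=\omega-\omega'$, so $\log\nu$ is bounded along our curve. Consequently, $\chib_f=\nu^{-1}\chib'$ is bounded there. Evaluating (\ref{slide_eqn}) on $(\dot c,\dot c)$ gives
$$f''+2\,\omega(\dot c)f'+\mathcal{E}(\dot c,\dot c)f=(\chib_f-\chib_0)(\dot c,\dot c).$$
The coefficients and the right side are bounded, so $f$ has a finite limit at $x_*$. By completeness, the generator through $c(x_*)$ also meets $D'$.

It follows that the generator through $p$ meets $D'$, at distance at most $d(p_k,p)+d(q_k,q)$ from $q$. Letting $k\to\infty$ shows that it passes through $q$.
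\end{proof}

\begin{proposition}\label{horizon_prop}
Suppose $\Sigma$ has at least two ends. Assume either (G) with no horizons, or (F) with $|I|>7T$. Then a marginal dividing surface $S$ meets $M_3$, and $\Sigma\cong\R\times S$.
\end{proposition}
\begin{proof}
Choose a compact set $\Omega$ such that $\Sigma\setminus\Omega$ is the disjoint union of two open sets $Z^-$ and $Z^+$, neither relatively compact. In both cases, every vertical line meets $I^\pm(p)$ for each $p\in M_3$. Moreover, there is $[t_0,t_1]\subset I_3$ such that
\begin{equation}\label{cross_eqn}
p\ll q\quad\text{for all }p\in\{t_0\}\times\Omega,\ q\in\{t_1\}\times\Omega.
\end{equation}
In (G) this follows from compactness of $\Omega\times\Omega$. In (F) it holds because $|I_3|>T$.

Exhaust $\Sigma$ by compact neighborhoods $\Omega_n$ of $\Omega$, and put $Z_n^\pm=\overline{Z^\pm\setminus\Omega_n}$. Let $a_n$ be the latest time at which a causal curve can start over $Z_n^-$ and arrive over $\Omega$ by time $t_0$. This time is attained, since it suffices to consider subarcs over $\Omega_n$. Put $B_n=\{t\ge a_n\}\times Z_n^-$. Then $J^+(B_n)$ meets $\{t_0\}\times\Omega$. However, $I^+(B_n)$ does not, since otherwise one could start later.

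Let $\gamma_n$ be a causal curve from $B_n$ that arrives over $Z_n^+$ as early as possible. It exists for the same reason. It avoids $I^+(B_n)$, so it is an achronal null geodesic. It passes over $\Omega$ at some time. This time is at least $t_0$ by the previous paragraph, and at most $t_1$ by (\ref{cross_eqn}). In the limit, we obtain a null line $\gamma$ meeting $M_3$.

Every vertical line meets the disjoint sets $I^+(\gamma)$ and $I^-(\gamma)$. Hence $N=\pd I^+(\gamma)$ is a graph over all of $\Sigma$. By (\ref{setting_eqn}) and Proposition \ref{galloway_prop}b, it is smooth and totally geodesic, with complete generators. Lemma \ref{section_lem} gives $\Sigma\cong N\cong\R\times Q$. If $Q$ were noncompact, this product would have only one end. So $Q$ is compact.

Let $S$ be a section of $N$ through a point of $M_3$. It is acausal, as in the proof of Lemma \ref{leaf_lem}. Therefore it is a marginal dividing surface.
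\end{proof}

\subsection{Ends modeled on the Kerr throat}\label{asymptotic_sec}

Let $e_0$ be the future unit vector of $g_J$ along $\pd_\tau-r\pd_\varphi$. We measure tensors with the Riemannian metric $g_J+2e_0^\flat\otimes e_0^\flat$, and write $\nabla^J$ for the connection of $g_J$.

\begin{definition}
Suppose that, during an open interval, an end of $M$ is identified with the region $r\ge r_0$ of the Kerr throat, with $t=\tau$ and the same vertical lines. The end is \textit{comparable} to the Kerr throat if
$$|g|\le C,\qquad g(e_0,e_0)\le-C^{-1}.$$
It is \textit{asymptotic} to the Kerr throat if, for some $\epsilon>0$,
$$|g-g_J|+|\nabla^J(g-g_J)|\le Cr^{-\epsilon}.$$
The constants need only be uniform on compact time intervals.
\end{definition}

Comparability requires no decay and involves no derivatives. It includes the fall-off conditions of \cite{GHSS}, provided that their nondecaying terms leave $e_0$ uniformly timelike. Asymptotic ends are comparable.

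\begin{lemma}\label{comparable_lem}
In a comparable end, within a compact time interval, any two points with $r\ge R$ and time separation at least $C'/R$ are chronologically related. In particular, the end is thin.
\end{lemma}
\begin{proof}
There is $c>0$ such that $e_0+X$ is timelike for $g$ whenever $|X|\le c$. Timelike curves can therefore move in any spatial direction, relative to the vertical lines, at a speed comparable to $r$ per unit $\tau$. Reaching the final radius takes time $\lesssim\int_R^\infty r^{-2}dr$. Moving on the final sphere takes time $\lesssim R^{-1}$. The remaining time is spent on a vertical line.
\end{proof}

In an asymptotic end, the completeness required by (F) is automatic.

\begin{lemma}\label{asymptotic_lem}
A ray that tends to infinity in an asymptotic end, with $\tau$ tending to a limit $\tau_*$ inside the time interval, is affinely complete.
\end{lemma}
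\begin{proof}
We treat a future ray $\gamma$, far out in the end. Causality gives $|dr/d\tau|\lesssim r^2$, so $r^{-1}\lesssim\tau_*-\tau$. Achronality and Lemma \ref{comparable_lem} give the reverse inequality. Thus
\begin{equation}\label{rate_eqn}
r\sim(\tau_*-\tau)^{-1}.
\end{equation}
Let $s$ be an affine parameter, and put $E=|\dot\gamma|$, $p_\tau=g_J(\dot\gamma,\pd_\tau)$ and $p_\varphi=g_J(\dot\gamma,\pd_\varphi)$. Since $\dot\gamma$ is null for $g$,
$$E\sim|g_J(\dot\gamma,e_0)|\lesssim r^{-1}|p_\tau|+|p_\varphi|,\qquad\frac{d\tau}{ds}\sim\frac Er.$$
The fields $\pd_\tau$ and $\pd_\varphi$ are Killing for $g_J$, with norms $O(r)$ and $O(1)$. Also, $|\nabla^J_{\dot\gamma}\dot\gamma|\lesssim r^{-\epsilon}E^2$. Hence
$$r^{-1}\left|\frac{dp_\tau}{d\tau}\right|+\left|\frac{dp_\varphi}{d\tau}\right|\lesssim r^{1-\epsilon}E.$$
By (\ref{rate_eqn}), $r(\tau')\lesssim r(\tau)$ for $\tau'\le\tau$. Integrating, we obtain
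$$E(\tau)\lesssim1+\int_{\tau_0}^\tau(\tau_*-\tau')^{\epsilon-1}E(\tau')\,d\tau'.$$
Gronwall's inequality shows that $E$ is bounded. Therefore $s\gtrsim\int r\,d\tau$, which diverges by (\ref{rate_eqn}).
\end{proof}

\section{Statement and Proof of the Main Theorem}\label{main_sec}

We now specialize to four dimensions and $\Lambda=0$. The statement is in \S\ref{statement_sec}. The rigidity assertions are proved in \S\ref{rigidity_proof_sec} and the instability in \S\ref{instability_proof_sec}.

\subsection{The main theorem statement}\label{statement_sec}

\begin{theorem}\label{main_thm}
Let $(M,g)$, with $M=I\times\Sigma$, be an orientable four-dimensional sliced spacetime with $Ric(g)=0$. Suppose that $\Sigma$ has at least two ends.

I) Suppose the complement of a compact subset of $\Sigma$ is a finite union of ends, each asymptotic to a Kerr throat during $I$. Suppose the crossing time is at most $T$, and $|I|>7T$. Then the region
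$$\{t:[t-3T,t+3T]\subset I\}\times\Sigma$$
is isometric to an open subset of a Kerr throat.

II) Suppose every ray is complete, and one end is comparable to a Kerr throat during some open interval. Then $(M,g)$ is isometric to a Kerr throat. The second end need not be assumed if $g$ has a Killing field whose Komar integral over the spheres of the given end is nonzero.

III) Suppose every ray is complete, and that $(M,g)$ either has no horizons or contains a marginal dividing surface. Then $(M,g)$ is isometric to a Kerr throat or to the product of $\R^{1+1}$ with a flat torus.

IV) There is an absolute constant $\delta>0$ with the following property. For every $J>0$ and $j\ge2$, there is a sequence of smooth vacuum data on $\R\times S^2$ that equal the data of $g_J$ at $\tau=0$ outside a fixed compact set and converge to them in $C^j$, such that
\begin{itemize}
\item none is induced on a level set of $t$ in a null geodesically complete sliced vacuum spacetime, and
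\item none is induced at $\tau=0$ by a smooth vacuum metric $g$ on $\{|\tau|<12\}$ that satisfies $|g-g_J|\le\delta$ and is asymptotic to $g_J$ at both ends.
\end{itemize}
\end{theorem}

\begin{remark}
Propositions \ref{rigidity_prop}, \ref{thin_prop} and \ref{horizon_prop} also give (II) and (III) in every dimension at least four and for every $\Lambda\le0$. There the comparable end is replaced by a thin end, and the conclusion is that $(M,g)$ is a throat (\ref{throat_eqn}). In this generality the second end must be assumed.
\end{remark}

\subsection{Proof of rigidity}\label{rigidity_proof_sec}

We first identify the throats that Proposition \ref{rigidity_prop} can produce. The fiber $S$ is a closed orientable surface, and the trace of (\ref{horizon_eqn}) is
$$R(\sigma)=2\dv\omega+2|\omega|^2.$$
If $\omega=0$, then $S$ is a flat torus, and (\ref{chart_eqn}) is the flat product. Otherwise, $S$ is a sphere by the Gauss--Bonnet theorem. By \cite{DL}, together with the axisymmetric classification reviewed in \cite{KL}, the only solutions $(\sigma,\omega)$ of (\ref{horizon_eqn}) on the sphere with $\Lambda=0$ are those of the extremal Kerr horizons. The throat is determined by $(\sigma,\omega)$, so it is a Kerr throat.

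Part (III) now follows from Propositions \ref{horizon_prop} and \ref{rigidity_prop}.

For (II), the end is thin by Lemma \ref{comparable_lem}. Propositions \ref{thin_prop} and \ref{rigidity_prop} then show that $M$ is a throat. In particular, $\Sigma$ is homotopy equivalent to $S$. A sphere in the given end separates two noncompact regions, so it is homologically nontrivial. Since $\pi_2(T^2)=0$, this excludes the torus.

If $\Sigma$ had no other end, that sphere would bound a compact region. In vacuum, the form $*dZ^\flat$ is closed for every Killing field $Z$, so its Komar integral would vanish. This proves the last sentence of (II).

For (I), a ray on which $t$ stays in a compact subinterval tends to infinity in one of the ends. It is complete by Lemma \ref{asymptotic_lem}. So we are in setting (F), and Propositions \ref{horizon_prop} and \ref{rigidity_prop} embed $M_3$ in a throat. Since $\Sigma\cong\R\times S$, the torus is excluded as before.

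\subsection{Proof of instability}\label{instability_proof_sec}

Take the data from Proposition \ref{data_prop}. None of them can be induced on a hypersurface in a Kerr throat or in a flat spacetime.

Outside the compact set, the spheres of constant $r$ are marginal. In any sliced spacetime having these data on a level set of $t$, they are also dividing. By (III), such a spacetime cannot be null complete.

Next, suppose $|g-g_J|\le\delta$ on $\{|\tau|<12\}$. For small $\delta$, this spacetime is sliced, and radial curves with
$$\left|\frac{d}{d\tau}\arctan r\right|\le1-C\delta$$
are timelike. Given two points of $\Sigma$, travel from the first far into an end, change the angles there, and return to the second. For one of the two ends, the total variation of $\arctan r$ is less than $\pi$. The change of angles takes arbitrarily little time by Lemma \ref{comparable_lem}. So for small $\delta$, the crossing time is at most $T=3.3$.

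We have $7T<24$ and $3T<12$. If $g$ were vacuum and asymptotic to $g_J$ at both ends, then (I) would embed a neighborhood of $\{\tau=0\}$ in a Kerr throat. Hence $g$ cannot induce our data. This completes the proof of Theorem \ref{main_thm}.\qed

\appendix

\section{Compactly Supported Perturbations of the Throat Data}\label{data_sec}

This section is independent of the causal arguments above. It shows that their conclusion is not already forced by the constraint equations. The obstructions to solving the constraints are four quadratic charges, one for each Killing field. It was noted in \cite{AHMR} that such charges can be made to vanish at one instant for linearized solutions. We cancel them exactly in the nonlinear problem, using high-frequency waves in the manner of Isaacson \cite{Is}.

Write data as $\mathbf{d}=(\bar g,k)$, and let $\mathbf{d}_0$ be the data of $g_J$ at $\tau=0$.

\begin{proposition}\label{data_prop}
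For every $j\ge2$, there are smooth vacuum data arbitrarily close to $\mathbf{d}_0$ in $C^j$, and equal to $\mathbf{d}_0$ outside a fixed compact set, whose spacetime Weyl tensor is at some point neither zero nor of type D.
\end{proposition}

The Kerr throat has type D everywhere, with Weyl scalar proportional to $(1-i\cos\theta)^{-3}$ \cite{DRS}. So these data do not embed in it.

\subsection{The obstructions}

The constraint map is
$$\Phi(\bar g,k)=\left(R(\bar g)-|k|^2+(\tr k)^2,\ 2(\dv k-d\tr k)\right).$$
Let $D\Phi$ be its linearization at $\mathbf{d}_0$, and let $\mathcal{K}$ be the kernel of the adjoint. By Moncrief's theorem \cite{Mo}, on any connected open set $\mathcal{K}$ consists of the lapse and shift pairs $(\mathcal{N},X)$ of spacetime Killing fields. The sign convention for $X$ will not matter.

A local Killing field of $g_J$ preserves $\theta$ and the principal null directions. Its generic isotropy therefore consists of boosts, and there are at most four independent fields. These are the known fields \cite{BH}
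$$Z=\xi_f+(f+c_0)\pd_\varphi,\qquad f=c_1r+\sqrt{1+r^2}\,(c_2\cos\tau+c_3\sin\tau).$$
Here $\xi_f$ is the skew gradient of $f$ on $AdS_2$, lifted orthogonally to the fibers, with sign chosen so that $\xi_r=\pd_\tau-r\pd_\varphi$.

\begin{lemma}\label{no_causal_lem}
Every nonzero $(\mathcal{N},X)\in\mathcal{K}$ has $|\mathcal{N}|<|X|$ somewhere.
\end{lemma}
\begin{proof}
On the equator,
$$g_J(Z,Z)=J\left[4(f+c_0)^2-f^2-c_1^2+c_2^2+c_3^2\right].$$
If $(c_1,c_2)\ne0$, then $f$ is unbounded on $\{\tau=0\}$, so this expression is somewhere positive. Otherwise, it equals $J(4c_0^2+c_3^2)>0$ there.
\end{proof}

We use the local deformation theorem of Corvino and Schoen \cite[\S4]{CS} and Chru\'sciel and Delay \cite[\S3, \S5]{CD} in the following form.

\begin{proposition}\label{gluing_prop}
Let $\Omega$ be a smooth compact connected domain, $\Omega'$ a compact subset of its interior, and $j\ge2$. There are an integer $j'$ and a finite-dimensional space $W$, no nonzero element of which is $L^2$-orthogonal to $\mathcal{K}$, such that the following holds. For every smooth $\mathbf{h}$ supported in $\Omega'$ and sufficiently small in $C^{j'+2}$, there is a smooth $\mathbf{w}$ supported in $\Omega$, depending continuously on $\mathbf{h}$, with
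$$\Phi(\mathbf{d}_0+\mathbf{h}+\mathbf{w})\in W,\qquad\|\mathbf{w}\|_{C^j}\lesssim\|\Phi(\mathbf{d}_0+\mathbf{h})\|_{C^{j'}}.$$
\end{proposition}

\subsection{High-frequency waves}

On a small ball, choose a phase $\phi$ with $d\phi\ne0$ and a compactly supported amplitude $a$. Put $\nu=\nabla\phi/|d\phi|$, and choose a symmetric trace-free tensor $e$ with $|e|=1$ and $e(\nu,\cdot)=0$.

\begin{lemma}\label{wave_lem}
For large $\lambda$, there is a smooth perturbation
$$\mathbf{h}=\left(ae\cos\lambda\phi+O(\lambda^{-1}),\ \tfrac12\lambda|d\phi|\,ae\sin\lambda\phi+O(1)\right),$$
supported in the ball, such that each derivative costs at most a factor of $\lambda$ and $\|D\Phi(\mathbf{h})\|_{C^{j'}}\lesssim\lambda^{-1}$. For $(\mathcal{N},X)\in\mathcal{K}$,
\begin{equation}\label{charge_eqn}
\int(\mathcal{N},X)\cdot\tfrac12D^2\Phi(\mathbf{h},\mathbf{h})=-\frac{\lambda^2}{4}\int a^2|d\phi|^2(\mathcal{N}-X\cdot\nu)+O(\lambda).
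\end{equation}
\end{lemma}
\begin{proof}
Count the perturbation of $k$ as one derivative of the perturbation of $\bar g$. Up to nonzero factors, the principal symbol of $D\Phi$ in the direction $\nu$ is
$$(h,k)\mapsto\left(\tr h-h(\nu,\nu),\ k(\nu,\cdot)-(\tr k)\nu\right).$$
It annihilates the displayed leading terms, and it is surjective. So the errors can be removed one power of $\lambda$ at a time by algebraic corrections with the same phase and support. Finitely many steps give the stated bound.

The terms of order $\lambda^2$ in (\ref{charge_eqn}) can be computed with frozen coefficients. Take the metric $dx^2+(\delta_{ab}+h_{ab}(x))dy^ady^b$ and $k=k_{ab}(x)dy^ady^b$, with $h$ and $k$ trace-free. The quadratic part of $\Phi$ is
$$\left((h\cdot h')'-\tfrac14|h'|^2-|k|^2,\ \left(2(h\cdot k)'-h'\cdot k\right)dx\right).$$
Its average over a period of our wave is $\frac14\lambda^2a^2|d\phi|^2(-1,\nu)$. The oscillating part contributes $O(\lambda)$ after an integration by parts.
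\end{proof}

\subsection{Proof of Proposition \ref{data_prop}}

By Lemma \ref{no_causal_lem} and compactness of the unit sphere of $\mathcal{K}$, there are finitely many distinct points $x_i$ and unit vectors $\nu_i$ such that, on each nonzero element of $\mathcal{K}$, at least one of the functionals
$$(\mathcal{N},X)\mapsto\mathcal{N}(x_i)-X(x_i)\cdot\nu_i$$
is negative. Equivalently, zero is interior to their convex hull in $\mathcal{K}^*$. Choose $\Omega'$ and $\Omega$ with these points in the interior of $\Omega'$.

Take waves $\mathbf{h}_i$ from Lemma \ref{wave_lem} on small disjoint balls about the $x_i$, with direction $\nu_i$, phase zero and nonzero amplitude at $x_i$. Normalize them by $\int a_i^2|d\phi_i|^2=4$. Write the leading term of (\ref{charge_eqn}) as $-\lambda^2\ell_i(\mathcal{N},X)$. If the balls are small, zero is still interior to the convex hull of the $\ell_i$. So on a small closed ball of covectors $\zeta\in\mathcal{K}^*$ about zero, there are positive affine functions $\mu_i(\zeta)$ with $\sum_i\mu_i(\zeta)\ell_i=\zeta$.

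Put $\varepsilon=e^{-\lambda}$ and
$$\mathbf{h}^\zeta=\varepsilon\sum_i\sqrt{\mu_i(\zeta)}\,\mathbf{h}_i.$$
Then $\|\Phi(\mathbf{d}_0+\mathbf{h}^\zeta)\|_{C^{j'}}\lesssim\varepsilon/\lambda$. Proposition \ref{gluing_prop} gives corrections with $\|\mathbf{w}^\zeta\|_{C^j}\lesssim\varepsilon/\lambda$. Let $\mathbf{d}^\zeta=\mathbf{d}_0+\mathbf{h}^\zeta+\mathbf{w}^\zeta$.

Pair $\Phi(\mathbf{d}^\zeta)$ with $\mathcal{K}$. The linear term vanishes, because the perturbation has compact support. The quadratic terms containing $\mathbf{w}^\zeta$ and the cubic remainder are $O(\varepsilon^2\lambda)$. By (\ref{charge_eqn}), the pairing is the element
$$-\varepsilon^2\lambda^2\left(\zeta+O(\lambda^{-1})\right)$$
of $\mathcal{K}^*$, and it depends continuously on $\zeta$. For large $\lambda$, Brouwer's theorem gives a zero. For that $\zeta$, the element $\Phi(\mathbf{d}^\zeta)\in W$ is orthogonal to $\mathcal{K}$, so it vanishes. These vacuum data converge to $\mathbf{d}_0$ in $C^j$ as $\lambda\to\infty$.

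It remains to examine the Weyl tensor at $x_1$. Its electric part is $Ric(\bar g)+(\tr k)k-k\cdot k$, and its magnetic part is $\pm\operatorname{curl}k$. Combine them into a complex symmetric tensor $\mathcal{W}$. The form of the wave gives
$$\mathcal{W}-\mathcal{W}_0=c\,\varepsilon\lambda^2\,m\otimes m+O(\varepsilon\lambda),$$
where $m$ is a fixed nonzero complex null covector orthogonal to $\nu_1$, and $|c|$ is bounded above and below. Since $\mathcal{W}_0\ne0$, also $\mathcal{W}\ne0$.

Type D means that $\mathcal{W}=\Psi(\bar g-3n\otimes n)$ with $\Psi\ne0$ and $n$ a complex unit covector. Near $\mathcal{W}_0$, the quantities $\Psi$ and $n$ are smooth functions of $\mathcal{W}$ and $\bar g$, being determined by the simple eigenvalue and its eigenvector. If $\mathcal{W}$ had type D, the restriction of $\mathcal{W}-\mathcal{W}_0$ to the plane $n_0^\perp$ would therefore be a multiple of the metric, up to $o(\varepsilon\lambda^2)$. But $m$ is null and $n_0$ is not, so the restriction of $m\otimes m$ to this plane has rank one. Hence $\mathcal{W}$ does not have type D for large $\lambda$.\qed

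\end{document}
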